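\documentclass{article}
\usepackage{amssymb,mathtools,amsthm}
\usepackage[margin=2.6cm,a4paper]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Nc}{\mathcal N}
\DeclareMathOperator{\conv}{conv}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{hyp}{Assumption}
\renewcommand{\thehyp}{\Alph{hyp}}
\theoremstyle{definition}
\newtheorem{example}[theo]{Example}
\numberwithin{equation}{section}

\title{Averaged large deviations for random walks in random environment without ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the averaged large deviation principle for the velocity of a random walk with bounded jumps in an arbitrary i.i.d.\ environment on $\Z^d$. No ellipticity is required, and the walk may be trapped forever. The limiting logarithmic moment generating function is analytic wherever it exceeds its infimum. Under a mild non-degeneracy condition, this describes the rate function on the whole interior of its domain and gives exact asymptotics where it is strictly convex.
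\end{abstract}

\tableofcontents

\section{Introduction}

Fix $d\geq1$ and a finite set $R\subseteq\Z^d$. Let $\omega=(\omega_x)_{x\in\Z^d}$ be i.i.d.\ random probability vectors on $R$, with common law $Q$. The \emph{random walk in the environment} $\omega$ is the Markov chain $(X_n)$ that starts at $0$ and jumps from $x$ to $x+z$ with probability $\omega_x(z)$. Integrating its law over $\omega$ gives the \emph{averaged} (or annealed) law $P$, with expectation $E$. This paper is about the atypical values of the velocity $X_n/n$ under $P$.

\begin{defi}
The \emph{averaged large deviation principle} (LDP) holds with rate function $I$ if $I:\R^d\to[0,\infty]$ is lower semicontinuous and every Borel set $B\subseteq\R^d$ satisfies
\[
-\inf_{B^\circ}I\leq\liminf_{n\to\infty}\frac1n\log P(X_n/n\in B)\leq\limsup_{n\to\infty}\frac1n\log P(X_n/n\in B)\leq-\inf_{\overline B}I.
\]
\end{defi}

In dimension one, the LDP in a fixed environment (the quenched LDP) is due to Greven and den Hollander \cite{GdH}, and the averaged LDP to Comets, Gantert and Zeitouni \cite{CGZ}. In higher dimensions, the first quenched result is Zerner's \cite{Ze}. The averaged LDP was proved by Varadhan \cite{Va} and extended to mixing environments by Rassoul-Agha \cite{RA}. Our knowledge of the averaged LDP rests on two kinds of hypotheses.

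The first is \emph{uniform ellipticity}, which asks that the nearest-neighbour transition probabilities be bounded below by a deterministic positive constant. It is assumed in \cite{Va,RA}, and it lets the walk move between nearby points at a bounded cost, whatever its past. It excludes Dirichlet environments \cite{ST}. It also excludes the degenerate environments of \cite{BD,HS}, where some jumps are forbidden and the chain need not be irreducible. If the walk can never return to a site, the averaged LDP is just Cram\'er's theorem. To our knowledge, whether it holds for every $Q$ was an open question.

The second is \emph{ballisticity}, which is used to study the rate function. Varadhan expresses $I$ through a variational problem over processes, from which regularity is hard to read. Under uniform ellipticity and Sznitman's condition (T), Peterson and Zeitouni \cite{PZ} and Yilmaz \cite{Yi} showed that $I$ is analytic on some open set whose closure contains the typical velocity. Strict convexity on such a set is proved in \cite{Yi}. Velocities far from the typical one are studied in \cite{BMRS} when the disorder is small. We know of no description of the regularity of $I$ on its whole domain for $d\geq2$, even in the uniformly elliptic case.

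We remove both hypotheses. Theorem~\ref{theo:main} gives the averaged LDP for every $Q$. Theorem~\ref{theo:regular} gives the following alternative at every interior point $v$ of the domain: either $I$ is analytic and strictly convex near $v$, or $I$ is affine on the segment $[0,v]$.

The proof has a parallel in the work of Daures \cite{Da} on non-irreducible Markov chains, whose terminology we borrow. When trajectories cannot be concatenated, one can still run the subadditive method by slicing them, sorting the slices in an order that the chain can follow, and stitching them together. In \cite{Da}, the order is that of the communicating classes, and the slices are joined by short connecting words. Here the classes are random and connecting words may not exist. We order space by a linear form instead. Each trajectory is sliced into one \emph{bridge}, which crosses a slab, and two slices that make no progress. The bridges are stitched directly to each other. The time taken by all the other slices is spent at the very end in a single trap, which plays the role of the last class. Convex duality selects a linear form for which nothing is lost on the exponential scale. A second slicing, this time in the middle of a bridge, gives analyticity.

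Several other ingredients are classical. Bridges and their renewal structure come from the self-avoiding walk \cite{HW,Ke}, and they correspond to the regeneration times of \cite{SZ}. Under uniform ellipticity, our formula for $I(0)$ is in \cite{Va}. The passage from a renewal equation to analyticity is as in \cite{PZ,Yi}. Proposition~\ref{prop:gap} is a mass gap estimate in the sense of Ornstein--Zernike theory, and the exact asymptotics follow from it in the usual way. Such estimates are known for the self-avoiding walk \cite{CC} and for walks with purely attractive or purely repulsive self-interaction \cite{IV}. The self-interaction under $P$ is in general of neither type.

The remainder of this section contains the notation and the statements. Sections~\ref{sec:slicing} to~\ref{sec:existence} prove the LDP. Sections~\ref{sec:gap} and~\ref{sec:additional} prove the properties of the rate function. The appendix contains a classical lemma and some examples.

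\subsection{Notation}

\subsubsection{Environments and words}

Expectation over $\omega$ is denoted by $\mathbb E$. After discarding useless steps, we may assume that $\mathbb E\,\omega_0(z)>0$ for all $z\in R$. Let $S$ be the support of $Q$. It is compact, and we only consider environments with values in $S$. We set $r=\max_{z\in R}\|z\|_\infty$, so that $X_n$ takes at most $(2rn+1)^d$ values.

A \emph{word} is a finite, possibly empty, sequence of steps $u=u_1\ldots u_n\in R^n$. Its length is $|u|=n$. We write $x_k(u)=u_1+\dots+u_k$, $x(u)=x_{n}(u)$ and $u[i,j]=u_{i+1}\ldots u_j$. For $y\in\Z^d$ and $\theta\in\R^d$, let
\[
p^\omega_y(u)=\prod_{k=1}^{n}\omega_{y+x_{k-1}(u)}(u_k),\qquad p(u)=\mathbb E\,p_y^\omega(u),\qquad p_\theta(u)=p(u)e^{\theta\cdot x(u)}.
\]
Thus $p(u)$ does not depend on $y$, and it is the $P$-probability that the first $n$ steps spell $u$. We say that $u$, started from $y$, \emph{reads} the sites $y+x_k(u)$ with $0\leq k<n$. The weight of a set of words is the sum of the weights of its elements.

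We shall use the two finite convex functions
\[
\Lambda(\theta)=\limsup_{n\to\infty}\frac1n\log E\,e^{\theta\cdot X_n},\qquad
\Phi(\theta)=\log\max_{q\in S}\sum_{z\in R}q(z)e^{\theta\cdot z},
\]
and the constant $\lambda_0=\inf\Phi\in[-\infty,0]$. The Legendre transform of a function $g$ is $g^*(v)=\sup_\theta(\theta\cdot v-g(\theta))$. The symbol $\vee$ denotes a maximum.

\subsubsection{Cut times and bridges}

The following notions depend on a vector $\ell\in\R^d$. An integer $k\in\{0,\ldots,|u|\}$ is a \emph{cut time} of $u$ if
\[
\ell\cdot x_i(u)<\ell\cdot x_k(u)\quad\text{for all }0\leq i<k,\qquad
\ell\cdot x_j(u)\geq\ell\cdot x_k(u)\quad\text{for all }k\leq j\leq|u|.
\]
A word $u$ is a \emph{bridge} if $0$ and $|u|$ are both cut times. In particular, the empty word is a bridge. Let $\Nc$ be the set of words $u$ that have no cut time in $\{1,\ldots,|u|-1\}$. The non-empty bridges that belong to $\Nc$ are called \emph{atoms}, and their set is denoted by $\Ac$.

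\begin{lem}\label{lem:cut}
The integer $|u|$ is a cut time of $uu'$ if and only if $|u|$ is a cut time of $u$ and $0$ is a cut time of $u'$. In that case, the cut times of $uu'$ are those of $u$ together with those of $u'$ shifted by $|u|$, and $p(uu')=p(u)p(u')$.
\end{lem}

\begin{proof}
The equivalence restates the definition. When it holds, all the values of $\ell\cdot x_k(uu')$ with $k<|u|$ are smaller than all those with $k\geq|u|$, which gives the description of the cut times. For the same reason, $u$ started from $0$ and $u'$ started from $x(u)$ read disjoint sets of sites. The last claim follows by independence.
\end{proof}

Consequently, a concatenation of bridges is a bridge, and every bridge factors uniquely into atoms. Let $B_m(\theta)$ be the $p_\theta$-weight of the bridges of length $m$. This sequence is supermultiplicative. If some $z_+\in R$ satisfies $\ell\cdot z_+>0$, then $B_m(\theta)>0$ for all $m$, and Fekete's lemma shows that
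\begin{equation}\label{eq:b}
b_\ell(\theta):=\lim_{m\to\infty}\frac1m\log B_m(\theta)=\sup_{m\geq1}\frac1m\log B_m(\theta)\leq\Lambda(\theta).
\end{equation}
The function $b_\ell$ is then finite and convex. If there is no such $z_+$, the only bridge is the empty word, and \eqref{eq:b} holds with $b_\ell\equiv-\infty$.

\subsection{A non-degeneracy assumption}

Theorem~\ref{theo:main} has no hypothesis. The following one is used only in Theorem~\ref{theo:regular}.

\begin{hyp}\label{hyp:A}
The set $R$ is not contained in an affine hyperplane, and at least one of the following holds:
\begin{enumerate}
\item[(i)] $d\geq2$ and $0\notin R$;
\item[(ii)] with positive probability, $\omega_0(z)>0$ for all $z\in R$.
\end{enumerate}
\end{hyp}

When $d\geq2$ and $R=\{\pm e_1,\ldots,\pm e_d\}$, Assumption~\ref{hyp:A} holds whatever $Q$ is. Example~\ref{ex:arrows} shows that it cannot simply be dropped. We denote by $\Gamma$ the subgroup of $\Z^{d+1}$ generated by the vectors $(z,1)$, $z\in R$. Note that $(X_n,n)\in\Gamma$ for all $n$.

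\subsection{Main results}

\begin{theo}\label{theo:main}
Let $Q$ be arbitrary.
\begin{enumerate}
\item The averaged LDP holds with the convex rate function $I=\Lambda^*$, and the upper limit that defines $\Lambda$ is a limit.
\item The function $I$ is finite exactly on $\conv R$, and $I(0)=-\inf\Lambda=-\lambda_0$.
\item The function $\Lambda$ is real-analytic on the open set $U=\{\theta\in\R^d\mid\Lambda(\theta)>\lambda_0\}$.
\end{enumerate}
\end{theo}

\begin{theo}\label{theo:regular}
Assume~\ref{hyp:A}, and let $V=\nabla\Lambda(U)$.
\begin{enumerate}
\item The set $V$ is open. On $V$, the function $I$ is real-analytic and has a positive definite Hessian.
\item If $v$ is an interior point of $\conv R$ and $v\notin V$, then $I$ is affine on $[0,v]$.
\item For every $v\in V$, there exists $c(v)\in(0,\infty)$ such that
\[
P(X_n=y_n)=(c(v)+o(1))\,n^{-d/2}e^{-nI(y_n/n)}
\]
whenever $(y_n,n)\in\Gamma$ and $y_n=nv+o(\sqrt n)$.
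\end{enumerate}
\end{theo}

We make no claim about the behaviour of $\Lambda$ at the boundary of $U$. In particular, we do not determine for which $Q$ the affine pieces are actually present.

\section{The Ruelle--Lanford function}

\begin{defi}
For $v\in\R^d$, let
\[
\underline s(v)=\lim_{\delta\to0}\liminf_{n\to\infty}\frac1n\log P(|X_n/n-v|<\delta),
\]
and define $\overline s(v)$ in the same way with an upper limit. If $\underline s=\overline s$, we say that the \emph{Ruelle--Lanford function} exists and equals $-\underline s$.
\end{defi}

The function $-\underline s$ is always lower semicontinuous. If $\underline s=\overline s$, the weak LDP holds with rate function $-\underline s$ \cite[Theorem 4.1.11]{DZ}. Since $X_n/n$ stays in the compact set $\conv R$, the full LDP then holds too. Both theorems will be deduced from the next two propositions.

\begin{prop}\label{prop:RL}
The Ruelle--Lanford function exists and equals $\Lambda^*$.
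\end{prop}

\begin{prop}\label{prop:gap}
Let $\theta\in U$. There exist $\ell\in\R^d$ and $c>0$ such that $\Lambda=b_\ell$ in a neighbourhood of $\theta$ and
\[
\sum_{u\in\Nc}p_\theta(u)\,e^{(c-\Lambda(\theta))|u|}<\infty.
\]
\end{prop}

\subsection{Slicing words}\label{sec:slicing}

In this section and the next, $\ell\in\R^d$ is arbitrary. We first bound the weight of the words that make little progress in the direction $\ell$. The bound holds in every environment, so it can be applied to one slice of a word even if the other slices read the same sites.

\begin{lem}\label{lem:back}
For every environment $\omega$, and all $y\in\Z^d$, $\theta\in\R^d$, $t\geq0$ and $a\in\R$,
\[
\sum_{|u|=t,\ \ell\cdot x(u)\leq a}p^\omega_y(u)\,e^{\theta\cdot x(u)}\leq e^{a+t\Phi(\theta-\ell)}.
\]
\end{lem}

\begin{proof}
In each term, $\theta\cdot x(u)\leq a+(\theta-\ell)\cdot x(u)$. Use this bound, drop the constraint on $x(u)$, and sum over the letters from the last to the first. Each letter contributes a factor of at most $e^{\Phi(\theta-\ell)}$.
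\end{proof}

Taking $\ell=0$ and $a=0$ shows that $\Lambda\leq\Phi$.

\begin{defi}[The slicing map]
Let $u$ be a word of length $n$. Let $j$ be the first time at which $\ell\cdot x_k(u)$ reaches its maximum over $0\leq k\leq n$. Let $i$ be the first time at which it reaches its minimum over $0\leq k\leq j$. The \emph{slices} of $u$ are
\[
u^-=u[0,i],\qquad u^0=u[i,j],\qquad u^+=u[j,n].
\]
\end{defi}

By construction, $u=u^-u^0u^+$, the word $u^0$ is a bridge, and $\ell\cdot x(u^\pm)\leq0$.

\begin{prop}\label{prop:slicing}
Let $\Fc$ be a set of bridges and let $s,t\geq0$. Then
\begin{equation}\label{eq:slicing}
p_\theta\big(\{u\mid |u^-|=s,\ u^0\in\Fc,\ |u^+|=t\}\big)\leq(2rs+1)^d\,e^{(s+t)\Phi(\theta-\ell)}\,p_\theta(\Fc).
\end{equation}
Consequently,
\begin{equation}\label{eq:sandwich}
b_\ell(\theta)\leq\Lambda(\theta)\leq b_\ell(\theta)\vee\Phi(\theta-\ell),\qquad\theta,\ell\in\R^d.
\end{equation}
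\end{prop}

\begin{proof}
Fix $y=x(u^-)$ and $u^0\in\Fc$. In a given environment,
\[
p_0^\omega(u)=p^\omega_0(u^-)\,p_y^\omega(u^0)\,p^\omega_{y+x(u^0)}(u^+).
\]
Multiply by $e^{\theta\cdot x(u)}$ and sum over $u^-$ and $u^+$. By Lemma~\ref{lem:back} with $a=0$, the result is at most
\[
e^{(s+t)\Phi(\theta-\ell)}\,p_y^\omega(u^0)\,e^{\theta\cdot x(u^0)}.
\]
Now take the expectation, and sum over $u^0$ and over the at most $(2rs+1)^d$ values of $y$. This proves \eqref{eq:slicing}. Together with \eqref{eq:b}, it gives
\[
E\,e^{\theta\cdot X_n}\leq(2rn+1)^d\sum_{s+m+t=n}e^{(s+t)\Phi(\theta-\ell)}B_m(\theta)\leq(2rn+1)^d(n+1)^2\,e^{n(b_\ell(\theta)\vee\Phi(\theta-\ell))},
\]
and \eqref{eq:sandwich} follows.
\end{proof}

\subsection{Traps and stitching}

The next lemma builds a finite trap with survival exponent close to $\lambda_0$. We do not know that the walk can leave this trap, so it has to come last.

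\begin{lem}\label{lem:trap}
Let $\lambda<\lambda_0$ be a real number. There exist a finite set $A\subseteq\{x\in\Z^d\mid\ell\cdot x\geq0\}$ and $c>0$ such that
\[
P(X_0,\ldots,X_t\in A)\geq c\,e^{t\lambda},\qquad t\geq0.
\]
\end{lem}

\begin{proof}
Fix $\lambda'\in(\lambda,\lambda_0)$. The function $(q,\theta)\mapsto\sum_zq(z)e^{\theta\cdot z}$ is continuous, linear in $q$ and convex in $\theta$, and the set $\conv S$ is compact and convex. By the minimax theorem \cite{Si}, the maximum over $q\in\conv S$ and the infimum over $\theta$ can be exchanged. Hence some $\bar q\in\conv S$ satisfies
\[
\inf_\theta\sum_z\bar q(z)e^{\theta\cdot z}=e^{\lambda_0}.
\]
By Lemma~\ref{lem:return}, some convolution power satisfies $\bar q^{*m}(0)\geq e^{m\lambda'}$, with $m\geq1$. Let
\[
\psi(x)=\sum_{k=0}^{m-1}e^{-k\lambda'}\bar q^{*k}(-x),\qquad A=\{x\mid\psi(x)>0\}.
\]
The set $A$ is finite and non-empty. For all $x$,
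\[
\sum_z\bar q(z)\psi(x+z)=e^{\lambda'}\big(\psi(x)-\mathbf 1_{x=0}+e^{-m\lambda'}\bar q^{*m}(-x)\big)\geq e^{\lambda'}\psi(x).
\]
The inequality between the outer terms is preserved when $\psi$ is translated. We may therefore assume that $0\in A$ and that $0$ minimizes $x\mapsto\ell\cdot x$ over $A$. The left-hand side is linear in $\bar q$, so for each $x\in A$ there exists $q_x\in S$ with $\sum_zq_x(z)\psi(x+z)\geq e^{\lambda'}\psi(x)$.

The probability vectors $q$ such that $q(z)\geq e^{\lambda-\lambda'}q_x(z)$ for all $z$ form a neighbourhood of $q_x$. Since $A$ is finite, the event
\[
\Big\{\sum_z\omega_x(z)\psi(x+z)\geq e^\lambda\psi(x)\ \text{ for all }x\in A\Big\}
\]
has positive probability. On this event, since $\psi$ vanishes outside $A$, induction on $t$ gives
\[
\sum_up_0^\omega(u)\,\psi(x(u))\geq e^{t\lambda}\psi(0),
\]
where the sum runs over the words of length $t$ that stay in $A$. Divide by $\max\psi$ and take the expectation.
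\end{proof}

\begin{prop}\label{prop:stitching}
For every $\ell\in\R^d$, we have $-\underline s\leq(b_\ell\vee\lambda_0)^*$.
\end{prop}

\begin{proof}
Let $\beta_m(y)$ be the $p$-weight of the bridges $u$ with $|u|=m$ and $x(u)=y$. Let $\mathcal E\subseteq\R^d\times(-\infty,0]$ consist of the points
\[
\Big(\frac ym,\frac1m\log\beta_m(y)\Big)\quad\text{with }m\geq1,\ \beta_m(y)>0,\qquad\text{and}\qquad(0,\lambda)\quad\text{with }\lambda<\lambda_0.
\]
If $\mathcal E$ is empty, then $b_\ell\vee\lambda_0\equiv-\infty$ and there is nothing to prove. Otherwise, consider a convex combination
\[
(v,\sigma)=\sum_{i=1}^k\alpha_i\Big(\frac{y_i}{m_i},\frac1{m_i}\log\beta_{m_i}(y_i)\Big)+\alpha_0\,(0,\lambda)
\]
of points of $\mathcal E$, where $\alpha_0=0$ if $\lambda_0=-\infty$. Given $n$, let $N_i=\lfloor\alpha_in/m_i\rfloor$ and $t=n-\sum_{i\geq1}N_im_i$. Then $t\geq0$ and $t=\alpha_0n+O(1)$.

For $i=1,\ldots,k$ in turn, we stitch together $N_i$ bridges of length $m_i$ and displacement $y_i$. If $\alpha_0>0$, we append a word of length $t$ that stays in the set $A$ of Lemma~\ref{lem:trap}; such a word has $0$ as a cut time. If $\alpha_0=0$, we leave the last $t=O(1)$ steps free. The lengths of the pieces are prescribed, so different choices of pieces give different words. By Lemma~\ref{lem:cut}, there are constants $c',C>0$ such that
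\[
P(|X_n-nv|\leq C)\geq c'\,e^{\alpha_0n\lambda}\prod_{i=1}^k\beta_{m_i}(y_i)^{N_i}=e^{n\sigma+O(1)}.
\]
Hence $-\underline s\leq g$, where $g(v)=\inf\{-\sigma\mid(v,\sigma)\in\conv\mathcal E\}$.

The function $g$ is convex, nonnegative and not identically infinite. Its lower semicontinuous envelope is therefore $g^{**}$ \cite[Theorem 12.2]{Ro}. Since $-\underline s$ is lower semicontinuous, we get $-\underline s\leq g^{**}$. Finally, $g^*(\theta)=\sup_{(v,\sigma)\in\mathcal E}(\theta\cdot v+\sigma)$, so that
\[
g^*(\theta)\geq\lambda_0\qquad\text{and}\qquad B_m(\theta)\leq(2rm+1)^de^{mg^*(\theta)}.
\]
Thus $g^*\geq b_\ell\vee\lambda_0$, and $g^{**}\leq(b_\ell\vee\lambda_0)^*$.
\end{proof}

\subsection{Existence of the Ruelle--Lanford function}\label{sec:existence}

Bridges in different directions cannot be stitched to each other. This causes no loss, because a single direction serves for all tilts near a given one, and a Legendre transform only depends on a neighbourhood of the optimal tilt.

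\begin{proof}[Proof of Proposition~\ref{prop:RL}]
The exponential Chebyshev inequality gives $\overline s\leq-\Lambda^*$. We must show that $-\underline s\leq\Lambda^*$.

Let $\eta>0$ and $\lambda=\lambda_0+\eta$, with $\lambda=-\infty$ if $\lambda_0=-\infty$. The function $\Psi=\Lambda\vee\lambda$ is finite and convex, and $\Psi>\lambda_0$ everywhere. Let $v$ belong to the relative interior of $\{\Psi^*<\infty\}$. Then the supremum defining $\Psi^*(v)$ is attained at some $\theta$ \cite[Theorems 23.4 and 23.5]{Ro}. Since $\Psi(\theta)>\inf\Phi$, we can choose $\ell$ with $\Phi(\theta-\ell)<\Psi(\theta)$. By continuity, $\Phi(\cdot-\ell)<\Psi$ near $\theta$. Moreover, \eqref{eq:sandwich} gives
\[
b_\ell\vee\lambda\leq\Psi\leq b_\ell\vee\lambda\vee\Phi(\cdot-\ell).
\]
Hence $\Psi=b_\ell\vee\lambda$ near $\theta$.

It follows that $\theta$ is a local maximizer of the concave function $\theta'\mapsto\theta'\cdot v-(b_\ell\vee\lambda)(\theta')$, and therefore a global one. Thus $(b_\ell\vee\lambda)^*(v)=\Psi^*(v)$. Since $b_\ell\vee\lambda\leq(b_\ell\vee\lambda_0)+\eta$, Proposition~\ref{prop:stitching} yields
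\[
-\underline s(v)\leq(b_\ell\vee\lambda_0)^*(v)\leq(b_\ell\vee\lambda)^*(v)+\eta=\Psi^*(v)+\eta.
\]
Every point of $\{\Psi^*<\infty\}$ can be approached along a segment from the relative interior. As $\Psi^*$ is convex and $-\underline s$ is lower semicontinuous, the bound $-\underline s\leq\Psi^*+\eta$ holds on all of $\R^d$. We conclude by noting that $\Psi^*\leq\Lambda^*$ and letting $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}, parts 1 and 2]
The LDP follows from Proposition~\ref{prop:RL}. Since $X_n/n$ is bounded, Varadhan's lemma \cite[Theorem 4.3.1]{DZ} shows that $\frac1n\log E\,e^{\theta\cdot X_n}$ converges.

Clearly $I=\infty$ outside $\conv R$. For $z\in R$, we have $P(X_n=nz)\geq(\mathbb E\,\omega_0(z))^n$, by independence if $z\neq0$ and by Jensen's inequality if $z=0$. Thus $I$ is finite on $R$, and on $\conv R$ by convexity. Finally, $I(0)=-\inf\Lambda\geq-\lambda_0$ because $\Lambda\leq\Phi$, and $I(0)\leq-\lambda_0$ by Lemma~\ref{lem:trap}.
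\end{proof}

\subsection{Slicing atoms}\label{sec:gap}

In this section, we prove Proposition~\ref{prop:gap}. Fix $\theta\in U$ and let $\lambda=\Lambda(\theta)$. The vectors $\ell$ with $\Phi(\theta-\ell)<\lambda$ form a non-empty open set. We fix one with rational coordinates. By \eqref{eq:sandwich} and continuity, $\Lambda=b_\ell$ near $\theta$. In particular, some $z_+\in R$ satisfies $\ell\cdot z_+>0$. We set
\[
w(u)=p_\theta(u)e^{-\lambda|u|},\qquad\rho=e^{\Phi(\theta-\ell)-\lambda}<1.
\]
From now on, weights are $w$-weights. Let $N\geq1$ be an integer such that $N\ell\in\Z^d$. The \emph{height} of a site $x$ is the integer $h(x)=N\ell\cdot x$, and the height of a word $u$ is $h(x(u))$. Let $H=\max_{z\in R}|h(z)|\geq1$.

Define
\[
F(\theta',\lambda')=\sum_{u\in\Ac}p(u)\,e^{\theta'\cdot x(u)-\lambda'|u|}.
\]
The factorization of bridges into atoms gives $\sum_{m\geq0}B_m(\theta')e^{-m\lambda'}=\sum_{k\geq0}F(\theta',\lambda')^k$. Hence
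\begin{equation}\label{eq:F}
F(\theta',\lambda')<1\ \text{ if }\lambda'>b_\ell(\theta'),\qquad F(\theta',\lambda')\geq1\ \text{ if }\lambda'<b_\ell(\theta').
\end{equation}
By monotone convergence, $w(\Ac)=F(\theta,\lambda)\leq1$. For $a\geq1$, let $f_a$ be the weight of the atoms of height $a$, and set $f_0=1$. Then $\sum_{a\geq1}f_a\leq1$. It follows that
\begin{equation}\label{eq:renewal}
\text{the bridges of any given height have weight at most }1.
\end{equation}
Indeed, this weight is the probability that a possibly defective renewal process with increment law $(f_a)_{a\geq1}$ visits that height.

\begin{lem}\label{lem:atom}
Let $\sigma_t(a)=\sum_{b\geq0,\ |b-a|\leq H(t+1)}f_b$. For all integers $a,a'\geq1$,
\[
f_{a+a'}\leq H^2e^H\sum_{t\geq0}(2rt+1)^d\rho^t\,\sigma_t(a)\,\sigma_t(a').
\]
\end{lem}

\begin{proof}
Let $u$ be an atom of length $n$ and height $a+a'$, and write $h_k=h(x_k(u))$. Let $i$ be the first time with $h_i\geq a$. Let $j_0\geq i$ be the first time such that $h_k\geq a$ for all $k\in[j_0,n]$. Let $j$ be the first time in $[j_0,n]$ at which $h_k$ reaches its minimum over this interval. Both $h_i$ and $h_j$ belong to $[a,a+H)$. We slice $u$ as $u^1\zeta u^2$, where
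\[
u^1=u[0,i],\qquad\zeta=u[i,j],\qquad u^2=u[j,n].
\]
The words $u^1$ and $u^2$ are bridges, and $u^1$ is not empty. With $t=|\zeta|$, we have
\begin{equation}\label{eq:heights}
h_k<a\ \text{ for }k<i,\qquad a-Ht\leq h_k<a+H(t+1)\ \text{ for }i\leq k\leq j,\qquad h_k\geq a\ \text{ for }k\geq j.
\end{equation}

Let $b$ be the height of the first atom of $u^1$, so that $b<a+H$. If $b\leq a-Ht$, then by \eqref{eq:heights} the end of this atom is a cut time of $u$. It differs from $0$, and it differs from $n$ because $b<a+a'$. This is impossible since $u$ is an atom. Hence $|b-a|\leq H(t+1)$. Given $b$, the rest of $u^1$ is a bridge whose height takes at most $H$ values. By \eqref{eq:renewal}, the words $u^1$ that can occur with a given $t$ have weight at most $H\sigma_t(a)$.

Let $b'$ be the height of the last atom of $u^2$, with $b'=0$ if $u^2$ is empty. Then $b'\leq a'$. If $u^2$ is empty, then $a'=h_j-a<H$. Otherwise, its last atom starts at height $a+a'-b'$, at a time in $\{1,\ldots,n-1\}$. If $a'-b'\geq H(t+1)$, this time is a cut time of $u$ by \eqref{eq:heights}, which is impossible. In both cases $|b'-a'|\leq H(t+1)$. As before, the words $u^2$ that can occur with a given $t$ have weight at most $H\sigma_t(a')$.

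Now fix $t$, $u^1$, $u^2$ and $y=x(\zeta)$, and sum $w(u)$ over the corresponding atoms $u$. Since $\ell\cdot y\leq H$, Lemma~\ref{lem:back} bounds the contribution of $\zeta$ by $e^H\rho^t$ in every environment. By \eqref{eq:heights}, the word $u^1$ started from $0$ and the word $u^2$ started from $x(u^1)+y$ read disjoint sets of sites. The sum is therefore at most $e^H\rho^t\,w(u^1)\,w(u^2)$. It remains to sum over the at most $(2rt+1)^d$ values of $y$, then over $u^1$, $u^2$ and $t$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
We first show that $f_a$ decays exponentially. Choose $\gamma>0$ with $\rho e^{2\gamma H}<1$, and let
\[
M_a=\sup_{b\geq0}e^{-\gamma|b-a|}f_b,\qquad a\geq0.
\]
We have $f_a\leq M_a\leq1$ and $M_0=1$. Also $M_a\to0$, because $f_b\to0$. Since
\[
\sigma_t(a)\leq(2H(t+1)+1)\,e^{\gamma H(t+1)}M_a,
\]
Lemma~\ref{lem:atom} provides a constant $C\geq1$ such that $f_{a+a'}\leq CM_aM_{a'}$ for all $a,a'\geq1$. This bound is obvious when $a=0$ or $a'=0$.

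Given $a,a',b\geq0$, let $b_1=\min(a,b)$ and $b_2=b-b_1$. Then $|b-a-a'|=|b_1-a|+|b_2-a'|$. The triangle inequality gives $e^{-\gamma|b_1-a|}M_{b_1}\leq M_a$, and likewise for $b_2$ and $a'$. Hence
\[
e^{-\gamma|b-a-a'|}f_b\leq C\,e^{-\gamma|b_1-a|}M_{b_1}\,e^{-\gamma|b_2-a'|}M_{b_2}\leq CM_aM_{a'}.
\]
Taking the supremum over $b$, we get $M_{a+a'}\leq CM_aM_{a'}$. If $a_0\geq1$ is such that $CM_{a_0}\leq1/2$, then $f_a\leq M_a\leq2^{-\lfloor a/a_0\rfloor}$ for all $a$.

We now pass from heights to lengths. Let $\varepsilon=\frac12\log(1/\rho)$. By Lemma~\ref{lem:back}, the words of length $n$ with $\ell\cdot x(u)\leq\varepsilon n$ have weight at most $\rho^{n/2}$. The atoms of length $n$ thus have weight at most $\rho^{n/2}+\sum_{a>\varepsilon n}f_a$, which decays exponentially. Therefore,
\[
K_c:=1\vee\sum_{u\in\Ac}w(u)e^{c|u|}
\]
is finite for small $c>0$, and it tends to $1$ as $c\to0$ by dominated convergence. Fix $c>0$ such that $\rho e^cK_c^H<1$.

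Finally, let $u\in\Nc$ have slices $u^-,u^0,u^+$, with $|u^-|=s$ and $|u^+|=t$. We claim that $u^0$ consists of at most $H(s+t)+1$ atoms. Suppose that it has more. Each atom has height at least $1$, so the end of the $(Hs+1)$-th atom lies more than $Hs$ above the start of $u^0$ and more than $Ht$ below its end. It is then above every site visited by the slice $u^-$ and below every site visited by the slice $u^+$. This gives a cut time of $u$ other than $0$ and $|u|$, a contradiction. By the claim and \eqref{eq:slicing},
\[
\sum_{u\in\Nc}w(u)e^{c|u|}\leq\sum_{s,t\geq0}(2rs+1)^d(\rho e^c)^{s+t}\sum_{k=0}^{H(s+t)+1}K_c^k<\infty.\qedhere
\]
\end{proof}

\subsection{Additional properties of the rate function}\label{sec:additional}

We keep the notation of Section~\ref{sec:gap}.

\subsubsection{Analyticity and strict convexity}

\begin{proof}[Proof of Theorem~\ref{theo:main}, part 3]
Since $\|x(u)\|_\infty\leq r|u|$, Proposition~\ref{prop:gap} shows that $F$ is holomorphic in a complex neighbourhood of $(\theta,\lambda)$. Near $\theta$, the function $b_\ell=\Lambda$ is continuous, so \eqref{eq:F} gives
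\begin{equation}\label{eq:implicit}
F(\theta',\Lambda(\theta'))=1
\end{equation}
for $\theta'$ near $\theta$. The derivative of $F$ in its second variable at $(\theta,\lambda)$ is $-\sum_{u\in\Ac}|u|w(u)<0$. By the analytic implicit function theorem, $\Lambda$ is analytic near $\theta$.
\end{proof}

In particular, $w$ is a probability measure on $\Ac$.

\begin{lem}\label{lem:group}
Assume~\ref{hyp:A}. The vectors $(x(u),|u|)$, where $u\in\Ac$ and $p(u)>0$, generate $\Gamma$.
\end{lem}

\begin{proof}
Let $\Gamma'\subseteq\Gamma$ be the group that they generate. It contains $(x(u),|u|)$ for every bridge $u$ with $p(u)>0$. In particular, it contains $(z_+,1)$. For any word $\zeta$, the word $z_+^k\zeta z_+^k$ is a bridge when $k$ is large, where the exponent denotes repetition. If this bridge has positive probability, then $(x(\zeta),|\zeta|)\in\Gamma'$.

Let $z\in R$. Under (ii), every word has positive probability, and we take $\zeta=z$. Under (i), we use that a word which visits no site twice has positive probability. If $z\notin\R z_+$, we again take $\zeta=z$. If $z\in\R z_+$, we pick $z'\in R\setminus\R z_+$ and take $\zeta=z'zz'$. The resulting bridge runs along three distinct parallel lines and visits no site twice, and we already know that $(z',1)\in\Gamma'$. In all cases, $(z,1)\in\Gamma'$.
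\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:regular}, parts 1 and 2]
Let $\theta\in U$, $v=\nabla\Lambda(\theta)$ and $\Sigma=\nabla^2\Lambda(\theta)$. Differentiating \eqref{eq:implicit} twice gives
\[
(\xi\cdot\Sigma\xi)\sum_{u\in\Ac}|u|w(u)=\sum_{u\in\Ac}w(u)\big(\xi\cdot x(u)-|u|\,\xi\cdot v\big)^2,\qquad\xi\in\R^d.
\]
If this quantity vanishes, Lemma~\ref{lem:group} shows that $\xi\cdot z=\xi\cdot v$ for all $z\in R$, which forces $\xi=0$ by Assumption~\ref{hyp:A}. Thus $\Sigma$ is positive definite, and $\nabla\Lambda$ has an analytic local inverse $\vartheta$ defined near $v$. For $v'$ near $v$, we have $I(v')=\vartheta(v')\cdot v'-\Lambda(\vartheta(v'))$. Hence $I$ is analytic near $v$, with $\nabla I(v)=\theta$ and $\nabla^2I(v)=\Sigma^{-1}$. This proves part 1.

Now let $v\notin V$ be an interior point of $\conv R=\{I<\infty\}$. Then $v$ is a subgradient of $\Lambda$ at some point $\theta$, and $\theta\notin U$ because $v\notin V$. Hence $\Lambda(\theta)=\lambda_0=\inf\Lambda$, so $0$ is also a subgradient at $\theta$. The same is then true of $\alpha v$ for every $\alpha\in[0,1]$. This means that $I(\alpha v)=\alpha\,\theta\cdot v-\lambda_0$, which proves part 2.
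\end{proof}

\subsubsection{Exact asymptotics}

\begin{proof}[Proof of Theorem~\ref{theo:regular}, part 3]
Let $v=\nabla\Lambda(\theta)$ with $\theta\in U$, and set $\varphi_n(\xi)=\sum_{|u|=n}w(u)e^{\mathrm i\xi\cdot x(u)}$. The group $\Gamma_0=\{y\mid(y,0)\in\Gamma\}$ has rank $d$ and contains $X_n-y_n$. Let $T$ be a closed fundamental parallelepiped, centred at $0$, of the lattice $\{\xi\mid\xi\cdot\Gamma_0\subseteq2\pi\Z\}$. By Fourier inversion,
\begin{equation}\label{eq:fourier}
P(X_n=y_n)\,e^{\theta\cdot y_n-n\lambda}=\frac1{|T|}\int_T\varphi_n(\xi)e^{-\mathrm i\xi\cdot y_n}\,\mathrm d\xi.
\end{equation}

To a set of words we attach the series $\sum_uw(u)e^{\mathrm i\xi\cdot x(u)}s^{|u|}$, where $s\in\mathbb C$. Let $G$, $G_0$, $G_-$ and $G_+$ be the series of, respectively, the atoms, the words with no cut time, the words $u$ whose only cut time is $|u|$, and the words whose only cut time is $0$. These four sets are contained in $\Nc$. By Proposition~\ref{prop:gap}, the four series converge uniformly for $\xi\in\R^d$ and $|s|\leq e^c$. The empty word gives $G_\pm(0,1)\geq1$. Splitting each word at all its cut times and using Lemma~\ref{lem:cut}, we obtain
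\[
\sum_{n\geq0}\varphi_n(\xi)s^n=G_0(\xi,s)+\frac{G_-(\xi,s)\,G_+(\xi,s)}{1-G(\xi,s)},\qquad|s|<1.
\]

Suppose that $G(\xi,s)=1$ with $\xi\in T$ and $|s|\leq1$. Since $w(\Ac)=1$, we have $e^{\mathrm i\xi\cdot x(u)}s^{|u|}=1$ for every atom $u$ of positive weight. By Lemma~\ref{lem:group}, $e^{\mathrm i\xi\cdot y}s^m=1$ for all $(y,m)\in\Gamma$. Hence $\xi=0$ and $s=1$. Moreover, $\partial_sG(0,1)>0$.

Choose $s_1\in(1,e^c)$ such that $1$ is the only zero of $1-G(0,\cdot)$ in the disc $|s|\leq s_1$. By Rouch\'e's theorem, if $\delta$ is small and $|\xi|\leq\delta$, then $1-G(\xi,\cdot)$ has exactly one zero $s(\xi)$ in this disc, this zero is simple, and $|1-G|$ is bounded below on the boundary circle. By the analytic continuation of \eqref{eq:implicit}, $s(\xi)=e^{\lambda-\Lambda(\theta+\mathrm i\xi)}$. The residue theorem gives, uniformly for $|\xi|\leq\delta$,
\[
\varphi_n(\xi)=\kappa(\xi)\,s(\xi)^{-n}+O(s_1^{-n}),\qquad\kappa(\xi)=\frac{G_-G_+}{s\,\partial_sG}\big(\xi,s(\xi)\big).
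\]
The function $\kappa$ is continuous and $\kappa(0)>0$. We also have
\[
s(\xi)^{-n}=\exp\Big(n\big(\mathrm i\,\xi\cdot v-\tfrac12\,\xi\cdot\Sigma\xi+O(|\xi|^3)\big)\Big).
\]
We take $\delta$ so small that $|s(\xi)|^{-n}\leq e^{-n\xi\cdot\Sigma\xi/4}$ for $|\xi|\leq\delta$.

By compactness, there exists $s_2\in(1,e^c)$ such that $1-G(\xi,s)\neq0$ whenever $\xi\in T$, $|\xi|\geq\delta$ and $|s|\leq s_2$. For these $\xi$, Cauchy's estimate gives $\varphi_n(\xi)=O(s_2^{-n})$ uniformly. In the region $|\xi|\leq\delta$, we substitute $\xi=\xi'/\sqrt n$ and use $y_n-nv=o(\sqrt n)$. By dominated convergence, $n^{d/2}$ times the right-hand side of \eqref{eq:fourier} tends to
\[
c(v):=\frac{\kappa(0)\,(2\pi)^{d/2}}{|T|\sqrt{\det\Sigma}}.
\]
Finally, $I(v)=\theta\cdot v-\lambda$ and $\nabla I(v)=\theta$, so Taylor's formula gives $nI(y_n/n)=\theta\cdot y_n-n\lambda+o(1)$.
\end{proof}

\appendix

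\section{A lemma on homogeneous walks}

The following fact is classical. We include a proof because the walk need not be irreducible.

\begin{lem}\label{lem:return}
Let $q$ be a probability vector on $R$, and let $\lambda$ be a real number with $\lambda<\inf_\theta\log\sum_zq(z)e^{\theta\cdot z}$. Then $q^{*m}(0)\geq e^{m\lambda}$ for some $m\geq1$.
\end{lem}

\begin{proof}
Let $\Pi$ be the set of probability vectors with mean $0$ that are carried by the support of $q$, and let $\mathrm{Ent}$ denote relative entropy. Cramér's rate function is the contraction of Sanov's. At the point $0$, this reads
\[
\inf_{\nu\in\Pi}\mathrm{Ent}(\nu\,|\,q)=-\inf_\theta\log\sum_zq(z)e^{\theta\cdot z}<-\lambda.
\]
The polytope $\Pi$ is defined by rational constraints, so its rational points are dense in it. Since $\mathrm{Ent}(\cdot\,|\,q)$ is continuous on $\Pi$, some rational $\nu\in\Pi$ satisfies $\mathrm{Ent}(\nu\,|\,q)<-\lambda$. If $m\nu$ has integer entries, then $m$ independent steps of law $q$ have empirical law $\nu$ with probability at least $(m+1)^{-|R|}e^{-m\,\mathrm{Ent}(\nu|q)}$ \cite[Lemma 2.1.9]{DZ}. On this event their sum is $0$. It suffices to take such an $m$ large enough.
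\end{proof}

\section{Examples}

\begin{example}[Reinforced and degenerate walks]
Let $R=\{\pm e_1,\ldots,\pm e_d\}$ and let $Q$ be a Dirichlet law with arbitrary positive parameters. Then $P$ is the law of the linearly reinforced walk on directed edges \cite{ST}. Both theorems apply. Since $\Phi(\theta)=\|\theta\|_\infty$, we have $I(0)=0$.

For $d\geq2$, both theorems also apply to the orthant model \cite{HS}, in which each site allows either the steps $e_1,\ldots,e_d$ or their opposites. The same goes for the balanced environment in which each site allows a single, uniformly chosen axis \cite{BD}.
\end{example}

\begin{example}[Random arrows]\label{ex:arrows}
Let $d=1$. Let $\omega_x=\delta_1$ with probability $\alpha\in(0,1)$, and $\omega_x=\delta_{-1}$ otherwise. The walk moves in a straight line until it meets an opposing arrow, and then oscillates forever. Hence
\[
\Lambda(\theta)=0\vee(\theta+\log\alpha)\vee(-\theta+\log(1-\alpha)).
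\]
This function is analytic on $U$ but not on $\R$. Moreover, $\nabla\Lambda(U)=\{-1,1\}$ is not open, so Theorem~\ref{theo:regular} fails without Assumption~\ref{hyp:A}.
\end{example}

\begin{example}[A finitely dependent environment]
Give the sites of $\Z^2$ independent uniform colours $c_x\in\{1,2\}$. From $x$, let the walk jump to $x+e_{c_x}$ if this site has colour $c_x$, and stay at $x$ otherwise. This environment is stationary and finitely dependent. The walk follows one axis for a geometric time and then stops. The averaged LDP holds, with $I(te_1)=I(te_2)=t\log2$ for $t\in[0,1]$ and $I=\infty$ elsewhere. This rate function is not convex, so independence cannot be weakened to finite dependence in Theorem~\ref{theo:main}.
\end{example}

\begin{thebibliography}{99}
\bibitem{GdH} A. Greven and F. den Hollander. Large deviations for a random walk in random environment. \emph{Ann. Probab.} 22 (1994).
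\bibitem{CGZ} F. Comets, N. Gantert and O. Zeitouni. Quenched, annealed and functional large deviations for one-dimensional random walk in random environment. \emph{Probab. Theory Related Fields} 118 (2000).
\bibitem{Ze} M. P. W. Zerner. Lyapounov exponents and quenched large deviations for multidimensional random walk in random environment. \emph{Ann. Probab.} 26 (1998).
\bibitem{Va} S. R. S. Varadhan. Large deviations for random walks in a random environment. \emph{Comm. Pure Appl. Math.} 56 (2003).
\bibitem{RA} F. Rassoul-Agha. Large deviations for random walks in a mixing random environment and other (non-Markov) random walks. \emph{Comm. Pure Appl. Math.} 57 (2004).
\bibitem{ST} C. Sabot and L. Tournier. Random walks in Dirichlet environment: an overview. \emph{Ann. Fac. Sci. Toulouse Math.} 26 (2017).
\bibitem{BD} N. Berger and J.-D. Deuschel. A quenched invariance principle for non-elliptic random walk in i.i.d.\ balanced random environment. \emph{Probab. Theory Related Fields} 158 (2014).
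\bibitem{HS} M. Holmes and T. S. Salisbury. Random walks in degenerate random environments. \emph{Canad. J. Math.} 66 (2014).
\bibitem{PZ} J. Peterson and O. Zeitouni. On the annealed large deviation rate function for a multi-dimensional random walk in random environment. \emph{ALEA} 6 (2009).
\bibitem{Yi} A. Yilmaz. Averaged large deviations for random walk in a random environment. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 46 (2010).
\bibitem{BMRS} R. Bazaes, C. Mukherjee, A. F. Ram\'irez and S. Saglietti. Quenched and averaged large deviations for random walks in random environments: the impact of disorder. \emph{Ann. Appl. Probab.} 33 (2023).
\bibitem{Da} L. Daures. Large deviations for non-irreducible Markov chains on Euclidean spaces. arXiv:2604.21663 (2026).
\bibitem{HW} J. M. Hammersley and D. J. A. Welsh. Further results on the rate of convergence to the connective constant of the hypercubical lattice. \emph{Quart. J. Math.} 13 (1962).
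\bibitem{Ke} H. Kesten. On the number of self-avoiding walks. \emph{J. Math. Phys.} 4 (1963).
\bibitem{SZ} A.-S. Sznitman and M. Zerner. A law of large numbers for random walks in random environment. \emph{Ann. Probab.} 27 (1999).
\bibitem{CC} J. T. Chayes and L. Chayes. Ornstein--Zernike behavior for self-avoiding walks at all noncritical temperatures. \emph{Comm. Math. Phys.} 105 (1986).
\bibitem{IV} D. Ioffe and Y. Velenik. Ballistic phase of self-interacting random walks. In \emph{Analysis and Stochastics of Growth Processes and Interface Models}, Oxford University Press, 2008.
\bibitem{DZ} A. Dembo and O. Zeitouni. \emph{Large Deviations Techniques and Applications}, 2nd edition. Springer, 1998.
\bibitem{Si} M. Sion. On general minimax theorems. \emph{Pacific J. Math.} 8 (1958).
\bibitem{Ro} R. T. Rockafellar. \emph{Convex Analysis}. Princeton University Press, 1970.
\end{thebibliography}

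\end{document}
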